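\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\s}{\mathfrak{s}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\SF}{\operatorname{sf}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Monopoles with bounded geometry, the Fr{\o}yshov invariant,
and volumes of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\section*{Introduction}

We say that a metric on a closed three-manifold has bounded geometry if its
sectional curvatures lie between $-1$ and $1$ and its injectivity radius is
at least $1$. Following Gromov, we measure the complexity of a closed,
connected, oriented three-manifold $Y$ by the infimum $V(Y)$ of the volumes
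of such metrics. Throughout, $C$ and $c$ are positive absolute constants,
which may change from line to line. Note that $V(Y)\geq c$.

Our subject is the size of the invariants of Seiberg-Witten Floer theory in
terms of this complexity. Lin and Lipnowski (\cite{LL}) asked for bounds on
the Fr{\o}yshov invariants of a hyperbolic rational homology sphere in terms
of quantities such as its volume and injectivity radius. They found such
bounds when there are no irreducible monopoles. Lin (\cite{Lin}) allowed
irreducible monopoles, but his bounds also depend on the first eigenvalue of
the Laplacian on coexact $1$-forms, which can be extremely small.

We show that no spectral hypothesis is needed, and that the true bound is
linear. For every rational homology sphere, the Fr{\o}yshov invariants, the
order of the $U$-torsion in Floer homology, and the invariants of Manolescu
are at most $CV(Y)$ in absolute value (Theorem \ref{main}). It follows that
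they are bounded linearly by the number of tetrahedra in any triangulation,
and, for $Y$ hyperbolic, by $C\vol(Y)/\sqrt{\min(1,\inj Y)}$. Both the
linear rate in $V(Y)$ and the power of the injectivity radius are optimal.
We have not computed the constant.

The method comes from Whyte's work on scalar curvature (\cite{Wh}). He shows
that the integral of the $\hat{A}$ form over a compact spin manifold of
non-negative scalar curvature is bounded by a multiple of the volume of the
boundary. The Atiyah-Patodi-Singer theorem and the Lichnerowicz formula
reduce this to bounds on an $\eta$ invariant and on a number of small
eigenvalues, and both are linear in the volume, with constants that see only
local geometry. We run this argument on the cylinder over $Y$. It shows that
the degree of a monopole is a \emph{negative} multiple of its action, up to
an error $CV(Y)$. Neither the degree nor the action is bounded in this way.
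But the maps of Floer theory decrease both, and so cannot decrease either
by much.

\section{Volume and Floer Homology}

Let $Y$ be a rational homology sphere with a spin$^c$ structure $\s$, and
fix a field of coefficients. The monopole Floer homology $\check{HM}(Y,\s)$
of \cite{KM} is a rationally graded vector space with an endomorphism $U$
of degree $-2$. The intersection $T$ of the images of the powers of $U$ is
called the \emph{tower}, and $\check{HM}/T$ is finite dimensional. The
lowest degree in $T$ is $-2h(Y,\s)$, where $h$ is the Fr{\o}yshov invariant
(\cite{Fr}). The \emph{torsion order} $u(Y,\s)$ is the least $k$ for which
$U^k$ kills $\check{HM}/T$. For spin structures Manolescu defines three
relatives $\alpha,\beta,\gamma$ of $-h$ (\cite{M2}), and for integral
homology spheres a fourth, $\kappa$, using $K$-theory (\cite{M3}).

Here is what was known for hyperbolic manifolds.

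\begin{theorem}(\cite{LL}) For hyperbolic rational homology spheres without
irreducible solutions of the Seiberg-Witten equations, $|h|$ has an
effective bound in terms of the volume and the injectivity radius.
\end{theorem}

\begin{theorem}(\cite{Lin}) For hyperbolic homology spheres, $|h|$ and $u$
have effective bounds in terms of the volume, the injectivity radius, and a
lower bound for the first eigenvalue $\lambda_1^*$ on coexact $1$-forms.
\end{theorem}

The second theorem is proved by bounding the degrees of all the monopoles.
The equations control the curvature of the connection, and $\lambda_1^*$
enters when one passes to the connection itself. This is expensive, since
$\lambda_1^*$ can be exponentially small in the volume of a hyperbolic
three-manifold even when the injectivity radius is bounded below
(\cite{Ru}).

To see what one may hope for, consider two examples. The connected sum of
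$n$ Poincar\'e spheres has $|h|=n$ and $V\leq Cn$, so no bound can be better
than linear in $V$. Next, $p$-surgery on the figure eight knot has a
spin$^c$ structure with $|h|=(p-1)/8$ (see (\ref{niwu}) below). For large
$p$ it is hyperbolic, of bounded volume, and its injectivity radius is
comparable to $p^{-2}$ (\cite{NZ}). Thus a bound for hyperbolic manifolds
must grow at least like $(\inj Y)^{-1/2}$.

The next two lemmas will let us work with $V(Y)$ alone. An estimate of the
same shape as the first, for the size of Heegaard diagrams, is due to Liu
(\cite{Liu}). In both it is enough to find a metric with curvature bounded
by $C$ whose unit balls have volume at least $c$, since by \cite{CGT} a
fixed rescaling of it has bounded geometry.

\begin{lemma}\label{hyp} If $Y$ is hyperbolic and $\iota=\min(1,\inj Y)$,
then $V(Y)\leq C\vol(Y)/\sqrt{\iota}$.
\end{lemma}

\begin{proof}
Fix a Margulis constant. There is an absolute $\ell_0$ such that the
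Margulis tube about a geodesic of length $\ell<\ell_0$ has radius at least
$2$. These tubes are disjoint, and outside them the injectivity radius is at
least $c$. Each is a quotient of $D^2\times\mathbb{R}$ by a screw motion
$(t,\theta,y)\mapsto(t,\theta+\theta_0,y+1)$, with metric
$$dt^2+P(t)^2d\theta^2+Q(t)^2dy^2,\qquad P=\sinh t,\quad Q=\ell\cosh t.$$
Let $P_0,Q_0$ be the values on the boundary. The volume of the tube is
$\tau=\pi\ell P_0^2$, which is comparable to the area $2\pi P_0Q_0$ of its
boundary. Every essential loop in this flat torus has length at least $c$,
so $\tau\geq c$.

Keep the outer collar of width $1$, and replace the rest by a metric of the
same form on a new interval. Moving inward, first hold $P$ constant and let
$Q$ grow exponentially to $\max(1,Q_0)$. Then hold $Q$ constant and let $P$
decay exponentially to $1$. Finally close up $dt^2+P^2d\theta^2$ with a
fixed cap. Smooth the corners so that the derivatives of $\log P$ and
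$\log Q$ are bounded outside the cap. The curvature is then bounded.

The level tori outside the cap have no essential loops shorter than $c$. In
the first stage this is because their metrics dominate a fixed multiple of
the boundary metric, and in the second because $P,Q\geq c$. Also $Q\geq c$
over the cap. So unit balls have volume at least $c$. The new tube has
volume at most
$$C\max(P_0,P_0Q_0)\leq C\bigl(\sqrt{\tau/\ell}+\tau\bigr)\leq
C\tau/\sqrt{\iota}.$$
Summing over the tubes gives the lemma.
\end{proof}

\begin{lemma}\label{tri} If $Y$ is glued from $\Delta$ tetrahedra, then
$V(Y)\leq C\Delta$.
\end{lemma}

\begin{proof}
After two barycentric subdivisions we may assume the triangulation is
simplicial. One more exhibits $Y$ as a cover of the double of a tetrahedron,
of degree $12\Delta$, branched over the $1$-skeleton. Remove balls about the
four vertices of the double. On what is left fix a metric, a product near
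the boundary, in which the six branch arcs have product neighborhoods
$D^2\times[0,1]$ with $D^2$ cylindrical near its boundary. Lift this metric
outside those neighborhoods. Where the branching index is $k$, replace $D^2$
by a rotationally symmetric disk whose circumference decays exponentially
inward, as in the last proof. It has area at most $Ck$.

We now have a metric of volume at most $C\Delta$ on the complement of some
balls in $Y$. Its boundary spheres have total area at most $C\Delta$, and
absolute bounds on their injectivity radii and on all derivatives of their
curvature. It remains to fill such a sphere $(\Sigma,g)$ by a ball of volume
at most $C\operatorname{area}(\Sigma)$.

Let $F$ be a conformal diffeomorphism from $\Sigma$ to the round sphere
$(S^2,g_0)$ taking three points at mutual distances at least $c$ to
$0,1,\infty$. Write $F^*g_0=r^2g$. In uniform isothermal charts of small
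fixed radius, $F$ is univalent and omits two of these three values. Such
functions form a normal family, so $r\leq C$. On smaller charts, after a
rotation of $S^2$, $F$ is therefore bounded and univalent. The Koebe
distortion theorem then bounds all derivatives of positive order of $\log r$
with respect to $g$.

Choose an absolute $C_0$ with $C_0-\log r\geq2$. In hyperbolic space, with
metric $dt^2+\sinh^2t\,g_0$, take the ball $t\leq C_0-\log r$. Its volume is
at most $C\int_{S^2}r^{-2}=C\operatorname{area}(\Sigma)$. On the collar
where $t'=C_0-\log r-t$ lies in $[0,1]$, the metric is
$(dt'+d\log r)^2+(r\sinh t)^2g$. This is uniformly equivalent to
$dt'^2+g$, with bounded derivatives. Interpolate between the two on the
collar and glue the ball in. The resulting closed manifold is homeomorphic,
hence diffeomorphic, to $Y$.
\end{proof}

\section{The Floer homotopy type}

\begin{theorem}\label{main} For every rational homology sphere $Y$ and every
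spin$^c$ structure $\s$,
$$|h(Y,\s)|\leq CV(Y),\qquad u(Y,\s)\leq CV(Y).$$
The same bound holds for $|\alpha|$, $|\beta|$ and $|\gamma|$ when $\s$ is
spin, and for $|\kappa|$ when $Y$ is an integral homology sphere.
\end{theorem}

All these numbers can be read off from one space, and we will prove the
theorem by describing its cells. Fix a metric of bounded geometry on $Y$, of
volume $V\leq CV(Y)$. By smoothing and rescaling (\cite{BMR}, \cite{CG}) we
may assume that each covariant derivative of its curvature has an absolute
bound.

We use the conventions of \cite{KM}. Let $S$ be the spinor bundle and $\rho$
Clifford multiplication. Let $D_0$ be the Dirac operator of a spin$^c$
connection with flat determinant, and put $D_b=D_0+\rho(b)$ for $b$ an
imaginary $1$-form. All inner products are real. The \emph{action} is the
Chern-Simons-Dirac functional
$$\cL(b,\phi)=-\frac12\int_Yb\wedge db+\frac12\int_Y\langle
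D_b\phi,\phi\rangle.$$
Its $L^2$ gradient is $(*db+q(\phi),D_b\phi)$, where $\langle
q(\phi),b\rangle=\frac12\langle\rho(b)\phi,\phi\rangle$. Its critical points
are the \emph{monopoles}.

Let $W=\ker d^*\oplus\Gamma(S)$ be the Coulomb slice. The group $G=S^1$ acts
on $W$, and in the spin case we may instead take $G=Pin(2)$. Write
$\mathbb{K}$ for the representation $\mathbb{C}$ or $\mathbb{H}$
respectively. The points with $\phi=0$ are fixed by $S^1$, and $G$ acts
freely on the others. Let $\pi$ be the orthogonal projection to $\ker d^*$,
and $\xi$ the imaginary function of mean zero with $d\xi=(1-\pi)q(\phi)$.
Define equivariant vector fields on $W$ by
$$v(b,\phi)=(*db+\pi q(\phi),\,D_b\phi),\qquad z(b,\phi)=(0,\,\xi\phi).$$
The first is the $L^2$ gradient of $\cL|_W$. The Seiberg-Witten flow in
Coulomb gauge is $\dot{x}=-(v+z)(x)$. Since $\cL$ is constant in the gauge
direction $(-d\xi,\xi\phi)$, we have
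\begin{equation}\label{gauge}
\langle v,z\rangle_{L^2}=\|d\xi\|_{L^2}^2.
\end{equation}
In particular the zeros of $v$ are monopoles.

The linear part of $v$ is $l=*d\oplus D_0$. Let $l'$ be $l$ plus the
projection to its kernel, and define the Sobolev norms $L^2_k$ on $W$ by
powers of $|l'|$. Let $W^\lambda$ be the sum of the eigenspaces of $l$ with
eigenvalues in $[-\lambda,\lambda]$, and $p^\lambda$ the orthogonal
projection to it. Let $W_-\subset W^\lambda$ be the sum of the negative
eigenspaces, and $m$ its real dimension.

\begin{theorem}\label{swf}(\cite{M1}, \cite{M2}, \cite{LM}) There is an $R$
such that every complete Seiberg-Witten trajectory which is bounded in
$L^2_5$ lies in the open ball of radius $R$. Let $B$ be the closed ball of
radius $2R$. For large $\lambda$, $N=B\cap W^\lambda$ is an isolating
neighborhood for the flow of $-p^\lambda(v+z)$. If $I$ is its equivariant
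Conley index, then the formal desuspension
$$SWF(Y,\s)=\Sigma^{-n\mathbb{C}}\Sigma^{-W_-}I$$
is an invariant of $(Y,\s)$, whose reduced $S^1$-Borel homology is
$\check{HM}(Y,\s)$, with its grading and its map $U$. Here $n$ is a
universal linear combination of $\eta(D_0)$, $\dim\ker D_0$, and the $\eta$
invariant of the signature operator.
\end{theorem}

In the spin case $n\mathbb{C}$ means $\frac{n}{2}\mathbb{H}$. Call a pointed
$G$-map \emph{local} if it is a $G$-homotopy equivalence on $S^1$-fixed
sets. We need two properties of $-h,\alpha,\beta,\gamma,\kappa$, regarded as
invariants of such formal desuspensions (\cite{M2}, \cite{M3}). Each is at
least as large on the target of a local map as on the source, and each takes
the value $r$ on $\Sigma^{r\mathbb{C}}S^0$.

We have no useful control of $R$, or of how large $\lambda$ must be, and
will need none. What we prove is that the cells of $I$ are attached in
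nearly decreasing order of dimension.

\begin{theorem}\label{cells} There is a positive integer $E\leq CV$ with the
following property. For large $\lambda$, $I$ is $G$-homotopy equivalent to a
space built from the base point by attaching finitely many cells in
succession. One is the unit disk of $W_-$, and for it we put $i_j=m$. The
others are free cells $G\times D^{i_j}$. There are numbers
$a_1\leq a_2\leq\cdots$, with $a_j=0$ for the disk of $W_-$, such that
$$\Bigl|\,i_j-m+\frac{a_j}{2\pi^2}\Bigr|\leq E.$$
Moreover $|n|\leq E$.
\end{theorem}

We first deduce Theorem \ref{main} from this. Let $I_j$ be the union of the
base point and the first $j$ cells, and let $o$ be the position of the disk
of $W_-$. For $\lambda$ large we can write $W_-=W'\oplus\mathbb{K}^E$. A
superscript $+$ denotes one point compactification.

\begin{proposition}\label{sandwich} There are local maps
$(W')^+\to I\to(W_-\oplus\mathbb{K}^E)^+$.
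\end{proposition}

\begin{proof}
The cells with $j<o$ are free and have $i_j\geq m-E$. So the homotopy groups
of $I_{o-1}$ vanish below $m-E$, and its only $S^1$-fixed point is the base
point. Restrict the attaching map of the disk of $W_-$ to the unit sphere of
$W'$. This sphere is obtained from its $S^1$-fixed set by attaching free
cells of dimension less than $\dim W'\leq m-2E$. The restriction is
therefore equivariantly null homotopic relative to the fixed set. The null
homotopy and the disk of $W'$ together give a local map
$g:(W')^+\to I_o\subset I$.

For the second map, begin with
$I_o\to I_o/I_{o-1}=(W_-)^+\subset(W_-\oplus\mathbb{K}^E)^+$. The target is
a sphere of dimension at least $m+2E$. The remaining cells are free and have
$i_j\leq m+E$, so the map extends over each in turn.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the proposition, each of $-h,\alpha,\beta,\gamma,\kappa$ is within $2E$
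of $-n$, and so has absolute value at most $3E$.

For the torsion order take $G=S^1$, and write $H$ for reduced Borel
homology. The map $U$ is onto on $H((W')^+)$, so the image of $g_*$ in
$H(I)$ lies in $T$. The composite of $g$ with $I_o\to(W_-)^+$ is homotopic
to the inclusion. Under the Thom isomorphisms this induces $U^E$, so it is
onto on $H$.

Take a non-zero homogeneous element of $H(I)/T$. Represent it by a
homogeneous class $x\in H(I_j)$ with $j$ as small as possible. Then
$j\neq o$, for otherwise we could subtract a class in the image of $g_*$ and
reduce $j$. By minimality $x$ has non-zero image in $H(I_j/I_{j-1})$, which
is concentrated in degree $i_j$. Thus $x$ has degree $i_j$. For $k\leq j$ we
have $a_k\leq a_j$, and hence $i_k\geq i_j-2E$. So $H(I_j)$ vanishes below
degree $i_j-2E$, and $U^{E+1}x=0$. This shows $u(Y,\s)\leq E+1$.
\end{proof}

We would like to obtain Theorem \ref{cells} from the Morse theory of
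$f=\cL|_{W^\lambda}$. The difficulty is that the gradient of $f$ is
$p^\lambda v$, while the flow is that of $-p^\lambda(v+z)$. In \cite{LM}
this is met by perturbing the equations and modifying the function. For our
purposes it is simpler to switch off $z$ near the monopoles. Let
$\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For $\sigma\in[0,1]$ put
$$w_\sigma=p^\lambda\bigl(v+(1-\sigma\chi(\|v\|_{L^2}/\varepsilon))\,z\bigr).$$

\begin{lemma}\label{grad} There is an $\varepsilon>0$ such that for all
large $\lambda$:
\begin{enumerate}
\item $N$ is an isolating neighborhood for the flow of $-w_\sigma$, for
every $\sigma$.
\item On $N$ we have $w_1=\nabla f$ where $\|v\|_{L^2}\leq\varepsilon$, and
$df(w_1)>0$ where $\|v\|_{L^2}\geq\varepsilon/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Bounds in this proof may depend on $Y$, $\s$ and the metric. If (1) fails
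for every $\varepsilon$, there are $\varepsilon_k\to0$,
$\lambda_k\to\infty$, $\sigma_k\in[0,1]$, and complete trajectories $x_k$ in
$B$ with $\|x_k(0)\|_{L^2_5}=2R$. Write the equation as
$\dot{x}_k+l'x_k=y_k$. As $L^2_5$ is an algebra, the $y_k$ are uniformly
bounded in $L^2_5$. Since $x_k$ is bounded, its component in an eigenspace
of $l'$ with eigenvalue $\mu>0$ is that of
$\int_{-\infty}^te^{-\mu(t-s)}y_k(s)\,ds$. For $\mu<0$ the same holds with
$-\int_t^\infty$. If $\mu_0$ is the least eigenvalue of $|l'|$, then
$$|\mu|^{1/2}e^{-|\mu t|}\leq|t|^{-1/2}e^{-\mu_0|t|/2},$$
and the right side is integrable in $t$. So the $x_k$ are uniformly bounded
in $L^2_{11/2}$. Their derivatives are bounded in $L^2_4$. By the Rellich
and Arzel\`a-Ascoli theorems a subsequence converges in $L^2_5$, locally
uniformly in $t$.

On $B$ the norm $\|z\|_{L^2}$ is at most a constant times $\|d\xi\|_{L^2}$,
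and so by (\ref{gauge}) at most a constant times $\|v\|_{L^2}$. The term
involving $\chi$ is thus $O(\varepsilon_k)$ in $L^2$. Hence the limit is a
bounded Seiberg-Witten trajectory, smooth by repetition of the estimate
above. It has norm $2R$ at time $0$, which contradicts Theorem \ref{swf}.

Now fix $\varepsilon$. The first half of (2) is the definition of $w_1$. The
sets $v(B)$ and $z(B)$ are precompact in $L^2$, so $p^\lambda$ converges to
the identity uniformly on them. By (\ref{gauge}),
$$df(w_1)=\|p^\lambda v\|^2+(1-\chi)\langle p^\lambda v,p^\lambda z\rangle
\geq\|v\|^2-o(1)$$
uniformly on $N$ as $\lambda\to\infty$. This gives the second half.
\end{proof}

Write $\nu(A)$ for the number of negative eigenvalues of a symmetric
operator $A$ on the real vector space $W^\lambda$. With Lemma \ref{grad} in
hand, everything comes down to the following estimate.

\begin{theorem}\label{index} We have $|n|\leq CV$. For all large $\lambda$,
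if $x\in N$ is a critical point of $f$, and $A$ is a symmetric operator
within $1$ of the Hessian of $f$ at $x$ in the $L^2$ operator norm, then
$$\Bigl|\,\nu(A)-m+\frac{f(x)}{2\pi^2}\Bigr|\leq CV.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{cells}]
By Lemma \ref{grad} and continuation (\cite{Co}, \cite{Fl}), $I$ is the
Conley index of $N$ for the flow of $-w_1$. The critical points of $f$ in
$N$ are stationary for this flow, and form a compact subset of the open set
$O=\operatorname{int}N\cap\{\|v\|_{L^2}<\varepsilon\}$.

Add to $f$ a small positive multiple of $\|\phi\|^2$, cut off invariantly
outside a small neighborhood of the origin. Since $b_1(Y)=0$, the origin is
then a non-degenerate critical point with negative space $W_-$, and it is
the only critical point with $\phi=0$. The others form a compact subset of
the part of $O$ where $G$ acts freely. A further small perturbation, made on
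the quotient of that part, makes their orbits non-degenerate. Call the
result $f'$. We have $f'(0)=0$, and $f'-f$ is supported in $O$ and is as
small in $C^2$ as we like.

The flow of $-w_1-\nabla(f'-f)$ then has the same Conley index in $N$. It is
the downward gradient flow of $f'$ on $O$, and $f'$ strictly decreases along
it on the rest of $N$. Equivariant Morse theory (\cite{Wa}), applied in an
isolating block relative to its exit set, builds $I$ by attaching the
negative disk bundles of the critical orbits in the order of their critical
values $a_j$. The origin contributes the disk of $W_-$, and a free orbit of
index $i$ contributes $G\times D^i$. If the perturbation is small enough,
each critical point of $f'$ is so near a critical point of $f$ that the two
values, and the two Hessians, differ by less than $1$. Theorem \ref{index}
now gives the required inequalities.
\end{proof}

\section{Index Theory}

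We prove Theorem \ref{index} with the three tools used in \cite{Wh}: the
Lichnerowicz formula, a count of small eigenvalues, and the index theorem
with its $\eta$ terms bounded by volume. The first gives the standard a
priori estimate. What matters is that it is local.

\begin{lemma}\label{apriori} If $(b,\phi)$ is a monopole then
$|\phi|^2\leq3$, and $db$ and each of its covariant derivatives have
absolute pointwise bounds.
\end{lemma}

\begin{proof}
Let $s\geq-6$ be the scalar curvature. The Lichnerowicz formula and the
equations give
$$0=\tfrac12d^*d|\phi|^2+|\nabla_b\phi|^2+\tfrac{s}{4}|\phi|^2+
\tfrac12|\phi|^4.$$
At a maximum of $|\phi|$ we get $|\phi|^2\leq3$. Hence
$|db|=|q(\phi)|=\frac12|\phi|^2\leq\frac32$. On any ball of radius
$\frac12$ we can change gauge so that $d^*b=0$ and $b$ has no normal
component on the boundary. In this gauge $\|b\|_{L^4_1}\leq C$ on the ball.
Interior elliptic estimates for $D_0\phi=-\rho(b)\phi$ and $*db=-q(\phi)$,
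$d^*b=0$ then bound all derivatives on the ball of radius $\frac14$. The
form $db$ does not depend on the gauge.
\end{proof}

Put $L_b=*d\oplus D_b$, acting on $W$, so that $L_0=l$. The next lemma is
the twisted form of the eigenvalue count in \cite{Wh}.

\begin{lemma}\label{count} If $(b,\phi)$ is a monopole then
$\Tr e^{-L_b^2}\leq CV$. In particular $L_b$ has at most $CV$ eigenvalues in
$[-4,4]$.
\end{lemma}

\begin{proof}
On coclosed forms $(*d)^2$ is the Hodge Laplacian. Both the Hodge Laplacian
and $D_b^2$ have the form $\nabla^*\nabla+\mathcal{R}$, with
$|\mathcal{R}|\leq C$ by Lemma \ref{apriori}. By Kato's inequality
(\cite{HSU}) their heat traces at time $1$ are at most $C$ times that of the
Laplacian on functions. In bounded geometry the scalar heat kernel at time
$1$ is at most $C$ (\cite{CGT}).
\end{proof}

\begin{theorem}\label{eta}(\cite{CG}, \cite{Ra}) Let $D$ be the signature
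operator or a spin$^c$ Dirac operator on a closed three-manifold. Then
$|\eta(D)|$ is at most a constant times the volume. The constant depends
only on a lower bound for the injectivity radius and on bounds for the
curvatures of the metric and the connection and their covariant derivatives.
\end{theorem}

Since it is essential here that the connection enters only through its
curvature, we recall the reason. One has
$$\eta(D)=\frac{1}{\sqrt{\pi}}\int_0^\infty t^{-1/2}\Tr(De^{-tD^2})\,dt.$$
The part with $t\geq1$ is at most $\Tr e^{-D^2}$ in absolute value. For
$t\leq1$ the pointwise trace of the kernel of $De^{-tD^2}$ is $O(t^{1/2})$,
because the singular terms of its expansion vanish identically (\cite{BF}).
The remainder in that expansion is gauge invariant and is controlled by the
local geometry.

By Lemma \ref{apriori}, then, $|\eta(D_b)|\leq CV$ for every monopole.
Taking the monopole $(0,0)$, and using Lemma \ref{count} for the kernel, we
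get $|n|\leq CV$.

For two bounded symmetric perturbations $A_0,A_1$ of $l$, let
$\SF(A_0,A_1)$ be the spectral flow along the segment joining them. This is
the net number of eigenvalues which pass from negative to non-negative,
counted with real multiplicity. Such perturbations form a convex set, so
$\SF$ is additive.

\begin{proposition}\label{flow} If $(b,\phi)$ is a monopole then
$$\Bigl|\,\SF(l,L_b)-\frac{\cL(b,\phi)}{2\pi^2}\Bigr|\leq CV.$$
\end{proposition}

\begin{proof}
Only the spinors contribute. The path $tb$ defines a connection on
$[0,1]\times Y$ whose positive Dirac operator is $\frac{d}{dt}+D_{tb}$. Its
first Chern form is $c_1=\frac{i}{\pi}d(tb)$. The metric is a product, so
the index form is $\frac18c_1^2$, and by Stokes' theorem its integral is
$-\frac{1}{8\pi^2}\int_Yb\wedge db$. Writing
$\bar\eta=\frac12(\eta+\dim_{\mathbb{C}}\ker)$, the theorem of \cite{APS}
gives
$$\tfrac12\SF(l,L_b)=-\frac{1}{8\pi^2}\int_Yb\wedge db+
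\bar\eta(D_b)-\bar\eta(D_0).$$
As $D_b\phi=0$, the first term on the right is $\cL(b,\phi)/4\pi^2$. The
other two are bounded by $CV$, by Theorem \ref{eta} and Lemma \ref{count}.
\end{proof}

The proportionality of index and action along loops of configurations is
used in \cite{KM}. An estimate of spectral flow by the Chern-Simons
functional, on a fixed manifold with a large perturbation, is central to
Taubes' proof of the Weinstein conjecture (\cite{Ta}). What we have added is
the linear dependence of the error on the volume. It remains to pass to
finite dimensions.

\begin{lemma}\label{finite} Let $K$ be bounded and symmetric, with $l+K$
invertible. Then for large $\lambda$,
$\nu(p^\lambda(l+K))=m-\SF(l,l+K)$.
\end{lemma}

\begin{proof}
The operators $p^\lambda Kp^\lambda$ converge strongly to $K$. The inclusion
of $L^2_1$ in $L^2$ is compact, so they converge in norm as maps
$L^2_1\to L^2$. For large $\lambda$ the segment from $l+K$ to
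$l+p^\lambda Kp^\lambda$ therefore consists of invertible operators, and
$\SF(l,l+K)=\SF(l,l+p^\lambda Kp^\lambda)$. The last path preserves
$W^\lambda$ and is constant on its orthogonal complement. Its spectral flow
is thus the drop in $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
Take any sequence $\lambda_k\to\infty$, with critical points $x_k$ and
operators $A_k$ as in the statement. It is enough to prove the inequality,
with an absolute constant, along a subsequence. The $x_k$ lie in $B$, so we
may assume they converge in $L^2_4$, and hence uniformly, to some
$(b,\phi)$. The limit is a zero of $v$, so it is a monopole, and
$f(x_k)\to\cL(b,\phi)$.

The Hessian of $\cL|_W$ at $(b,\phi)$ is the quadratic form
$$(b',\phi')\mapsto\langle *db',b'\rangle+\langle D_b\phi',\phi'\rangle+
2\langle\rho(b')\phi,\phi'\rangle.$$
As in \cite{Lin}, we treat the last term as a bounded perturbation. Its norm
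is at most $\sup|\phi|\leq\sqrt3$. So for large $k$, $A_k$ differs from
$p^{\lambda_k}L_b$ by less than $3$. Choose $\mu\in[3,4]$ with both
$L_b\pm\mu$ invertible. By the minimax principle,
$$\nu\bigl(p^{\lambda_k}(L_b+\mu)\bigr)\leq\nu(A_k)\leq
\nu\bigl(p^{\lambda_k}(L_b-\mu)\bigr).$$
By Lemma \ref{finite}, for large $k$ the outer terms are
$$m-\SF(l,L_b)-\SF(L_b,L_b\pm\mu).$$
The last spectral flow is bounded by the number of eigenvalues of $L_b$ in
$[-4,4]$, which is at most $CV$ by Lemma \ref{count}. Proposition
\ref{flow} now gives the inequality.
\end{proof}

Theorems \ref{cells} and \ref{main} are now proved.

\section{Applications}

Combining Theorem \ref{main} with Lemma \ref{hyp} answers the question of
\cite{LL}, up to the value of one absolute constant.

\begin{corollary} If $Y$ is a hyperbolic rational homology sphere, then for
every $\s$
$$|h(Y,\s)|+u(Y,\s)\leq\frac{C\vol(Y)}{\sqrt{\min(1,\inj Y)}}.$$
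The same bound holds for $|\alpha|,|\beta|,|\gamma|,|\kappa|$ in the cases
of Theorem \ref{main}.
\end{corollary}

The surgeries on the figure eight knot show that the square root cannot be
improved.

The module $\check{HM}$ is isomorphic to the Heegaard Floer homology $HF^+$,
and the correction term $d$ of \cite{OS} is $-2h$ (\cite{KLT}; see the
introduction of \cite{LM} for the gradings and further references). So Lemma
\ref{tri} gives a statement with no geometry in it. The corresponding bound
for Cheeger-Gromov $\rho$ invariants is due to Cha (\cite{Cha}).

\begin{corollary}\label{tet} If a rational homology sphere $Y$ is glued from
$\Delta$ tetrahedra, then $|d(Y,\s)|\leq C\Delta$ for every $\s$, and $U^k$
kills $HF_{red}(Y)$ for all $k\geq C\Delta$.
\end{corollary}

Since $d$ is invariant under homology cobordism, every manifold homology
cobordant to a sum of $k$ Poincar\'e spheres needs at least $ck$ tetrahedra.
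The torsion order gives more. Let $\Theta_\Delta$ be the subgroup of the
homology cobordism group generated by the homology spheres with at most
$\Delta$ tetrahedra. Similar subgroups, defined with a bound on
$\lambda_1^*$, are studied in \cite{Lin}.

\begin{corollary} The least $\Delta$ for which $\Theta_\Delta$ contains the
Brieskorn sphere $\Sigma(2k+1,4k+1,4k+3)$ lies between $ck$ and $Ck$.
\end{corollary}

\begin{proof}
Using layered solid tori about its three singular fibers, this manifold can
be glued from at most $Ck$ tetrahedra. For the lower bound take coefficients
in $\mathbb{F}_2$. By the K\"unneth formula, the torsion order of a
connected sum is at most the largest torsion order of a summand. So every
class in $\Theta_\Delta$ has a representative with $u\leq C\Delta$. The
connected Floer homology of \cite{HHL} depends only on the class, and is a
summand of $HF_{red}$ of every representative. For our Brieskorn sphere it
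is $\mathbb{F}_2[U]/U^k$ (see \cite{DHST}). Thus $k\leq C\Delta$.
\end{proof}

Next we have versions of the theorems of Donaldson and Furuta for manifolds
with boundary. Like Whyte's inequality, they hold up to a multiple of the
volume of the boundary, however large the interior is.

\begin{corollary} Let $X$ be a smooth, compact, oriented four-manifold whose
boundary is a homology sphere $Y$. If $X$ is negative definite, then
$c_1(\s)^2+b_2(X)\leq CV(Y)$ for every spin$^c$ structure $\s$ on $X$. If
$X$ is spin, then
$$\tfrac{10}{8}|\operatorname{sign}(X)|\leq b_2(X)+CV(Y).$$
\end{corollary}

\begin{proof}
In the first case $c_1(\s)^2+b_2(X)\leq4d(Y)$ (\cite{Fr}, \cite{OS}). In the
second, orient $X$ so that its signature is not positive. Then
$b_2^+(X)+\kappa(Y)\geq\frac18|\operatorname{sign}(X)|-1$ (\cite{M3}), and
$b_2=2b_2^++|\operatorname{sign}|$. Now apply Theorem \ref{main}.
\end{proof}

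There is also a consequence for knots. Let $\sigma(K)$ be the signature of a
knot $K\subset S^3$, normalized to be $-2$ for the right handed trefoil. The
concordance invariant $V_0(K)$ of knot Floer homology satisfies, for $p>0$
and a suitable spin$^c$ structure $\s_0$ (\cite{NW}),
\begin{equation}\label{niwu}
d(S^3_p(K),\s_0)=\frac{p-1}{4}-2V_0(K).
\end{equation}
Both $\sigma$ and $V_0$ can be exponentially large in the number of
tetrahedra of the exterior, as for torus knots on consecutive Fibonacci
numbers. Nevertheless one nearly determines the other. The relation between
signature and framing used in the proof is a combinatorial form of the one
found in \cite{DJLT}.

\begin{theorem} Suppose the exterior of $K$ is glued from $\Delta$
tetrahedra, with two triangles on the boundary and the meridian as an edge.
If $\sigma(K)\leq0$, as holds for $K$ or its mirror image, then
$$|4V_0(K)+\sigma(K)|\leq C\Delta.$$
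\end{theorem}

\begin{proof}
A second boundary edge has an integral slope $p_0$. By layering tetrahedra
on the boundary, $Y=S^3_p(K)$ can be glued from at most
$\Delta+|p-p_0|+C$ tetrahedra. For $p$ even and non-zero, let $\tilde{Y}$ be
the connected double cover. By \cite{APS} and the surgery formula of
\cite{CaG}, the $\eta$ invariants of the signature operators satisfy
$$|\eta(\tilde{Y})-2\eta(Y)|=\bigl|\,\sigma(K)+\tfrac{p}{2}-
\operatorname{sgn}(p)\bigr|.$$
Take such a $p$ within $2$ of $p_0$. Lemma \ref{tri} and Theorem \ref{eta}
give $|2\sigma(K)+p_0|\leq C\Delta$. As $\sigma(K)\leq0$, it follows that
$p_0\geq-C\Delta$. So there is a positive $p$ with $|p-p_0|\leq C\Delta$.
For this $p$, Corollary \ref{tet} and (\ref{niwu}) give
$|8V_0(K)-p|\leq C\Delta$. Adding the estimates proves the theorem.
\end{proof}

We have treated only rational homology spheres. The estimates on monopoles
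in the third section make no use of this hypothesis, but the finite
dimensional approximation does. It would be interesting to have the
four-dimensional inequalities for arbitrary boundaries, since they could
then be applied to large regions in open manifolds of bounded geometry, as
in \cite{Wh}. We also do not know whether the instanton Fr{\o}yshov
invariant is bounded linearly in $V(Y)$. In that theory index and action are
proportional with the opposite sign, and our argument gives nothing.

\end{document}
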